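\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{\varepsilon}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cL}{{\mathcal L}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\title{Invariance of the singular set under $C^{1,\alpha}$ bendings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
An isometric immersion of class $C^{1,\alpha}$ of a positively curved surface
into $\R^3$ is known to be smooth if $\alpha>2/3$, while it may be singular if
$\alpha<1/3$. We study bendings, that is, Lipschitz paths of such immersions,
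and prove that for $\alpha>1/3$ the singular set is the same at all times. The
statement is local: neither compactness nor boundary conditions are required.
In particular, every piece of a smooth, positively curved surface stays smooth
and locally convex when it is bent. In higher dimensions we obtain the
Beez--Killing rigidity theorem for bendings with $\alpha>1/3$, without any
convexity assumption. For surfaces, the exponent $1/3$ cannot be lowered.
\end{abstract}

\section{Introduction}

Which shapes a surface can take without being stretched depends strongly on the
regularity that one admits. A smooth surface in $\R^3$ with positive Gauss
curvature is locally convex. A smooth hypersurface with at least three non-zero
principal curvatures is even locally determined by its metric, by the theorem
of Beez and Killing. Both facts are lost in the class $C^1$, as was shown by
Nash and Kuiper \cite{Na,Ku}. For isometric immersions of positively curved
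surfaces in the H\"older classes $C^{1,\alpha}$, the known results are
\[
\text{smoothness for }\alpha>\tfrac23\,,\qquad
\text{flexibility for }\alpha<\tfrac13\,.
\]
The first goes back to Borisov \cite{Bo} and to Conti, De Lellis and
Sz\'ekelyhidi \cite{CDS}; see \cite{NN} for rigidity in Sobolev classes. The
second is due to Cao, Hirsch and Inauen \cite{CHI}. In dimension $n$,
flexibility holds for $\alpha<1/(2n-1)$ by \cite{In}. Where the transition takes
place is a well known question. The analogy with Onsager's conjecture points to
$1/3$, and other considerations point to $1/2$ \cite{Gr,DI}.

Here we address this question for bendings, where the surface is required to
reach its new shape by an isometric motion. This is the classical notion of
deformation of a surface \cite{Sa}. Continuous deformations of class $C^1$ have
been constructed by Bleecker \cite{Bl}. We ask for which $\alpha$ a bending can
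create singularities, remove them, or move them across the surface.

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\geq2$ without
boundary. It need not be compact or complete. A \emph{bending of class
$C^{1,\alpha}$} is a family of isometric immersions $u_t:M\to\R^{n+1}$,
$t\in[0,1]$, such that $t\mapsto u_t$ is Lipschitz with values in
$C^{1,\alpha}(\overline B)$ for every compact coordinate ball $\overline B$.
We call $x\in M$ a \emph{regular point} of $u_t$ if $u_t$ is $C^\infty$ near $x$
and
\begin{itemize}
\item for $n=2$, the Gauss curvature $K(x)$ is positive;
\item for $n\geq3$, the second fundamental form of $u_t$ at $x$ has rank at
least three.
\end{itemize}
Our main result is

\begin{theorem}\label{main}
Let $1/3<\alpha<1$ and let $u_t$ be a bending of class $C^{1,\alpha}$. Then the
set of regular points of $u_t$ does not depend on $t$.
\end{theorem}

Together with the classical theory of smooth immersions, this gives

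\begin{cor}
Let $u_t$ be as in Theorem \ref{main}, and let $u_0$ be smooth.
\begin{itemize}
\item[(i)] If $n=2$ and $K>0$, then every $u_t$ is smooth and locally convex.
\item[(ii)] If $n\geq3$, $M$ is connected, and the second fundamental form of
$u_0$ has rank at least three everywhere, then every $u_t$ is congruent to
$u_0$.
\end{itemize}
\end{cor}

In Proposition \ref{sharp} we insert a parameter into the scheme of \cite{CHI}
and confirm that (i) fails for every $\alpha<1/3$. We make no claim about
$\alpha=1/3$, about the optimal exponent for $n\geq3$, or about individual
immersions and merely continuous paths.

The mechanism behind Theorem \ref{main} is visible in the model equation
$\det D^2(\frac12|x|^2+w)=1$ in the plane. With the von K\'arm\'an bracket
$[w,w]=2\det D^2w$, it reads
\begin{equation}\label{toy}
2\Delta w+[w,w]=0\,.
\end{equation}
Suppose that $w$ has compact support. Test eq.~\eqref{toy} with $2\dot w$, test
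its time derivative with $w$, and subtract. The cubic terms cancel, and what
remains is $\frac{d}{dt}\int|Dw|^2=0$. The cubic terms make sense for
$\alpha>1/3$, for the same reason as in the proof of energy conservation for
the Euler equations by Constantin, E and Titi \cite{CET}. The cancellation is
related to the invariance of the total mean curvature under smooth bendings of
closed surfaces \cite{AR}.

This identity does not apply to an open piece of surface. Such a piece has many
smooth bendings, for which $\int|Dw|^2$ does grow, and singularities might
enter through its boundary. We therefore measure the energy relative to a
moving smooth solution, which is improved in an iteration. The outcome is that
a ball of radius $r$ with controlled curvature keeps its center regular for a
time of order $r^{1-\alpha}$. Since $r^{1-\alpha}\gg r$, the singular set cannot
advance at any positive speed, unless the curvature blows up ahead of it. We
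exclude this last possibility by an affine invariant estimate.

The equations are set up in Section \ref{model}. Section \ref{short} contains
the short time result. In Section \ref{growth} we control the curvature and
prove Theorem \ref{main}, and Section \ref{optimal} treats $\alpha<1/3$.

\medskip\noindent
{\bf Notation.} We write $\nabla$ for the Levi-Civita connection of $g$, $D$ for
derivatives in coordinates, and a dot for $\partial_t$. The unit normal of a
smooth isometric immersion $u$ is $\nu$, and $A=\nu\cdot\nabla^2u$. Geodesic balls are
denoted by $B_r(x_0)$, and $B_r$ is the ball about the origin in $\R^n$. We
regard $B_1$ as a subset of $\T=(\R/4\mathbb Z)^n$. For a path $z$ in a Banach
space $X$, $\nn{z}_X$ is the sum of $\sup_t\|z\|_X$ and the Lipschitz constant
of $z$.

In Sections \ref{model}--\ref{growth} we fix the bending, a compact set
$M_0\subset M$, an exponent $\beta\in(1/3,\alpha)$, and $m=n+7$, so that
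$H^m\subset C^6$. Centers $x_0$ lie in $M_0$, and radii $r$ are below a small
$r_0\leq1$. The positive constants $C,c,r_0$ may depend on these data; $C$ and
$c$ may vary from line to line.

\section{The model}\label{model}

{\bf The von K\'arm\'an bracket.} For scalar functions, with subscripts denoting
derivatives, let
\begin{align*}
[a,b]_{ij}&=a_{ii}b_{jj}+a_{jj}b_{ii}-2a_{ij}b_{ij}\\
&=\partial_{ij}(a_ib_j+a_jb_i)-\partial_{ii}(a_jb_j)-\partial_{jj}(a_ib_i)\,.
\end{align*}
The second line defines a distribution for $a,b\in C^1$. Given constants
$c_{ij}=c_{ji}$, we set
\[
[a,b]=\sum_{i<j}c_{ij}[a,b]_{ij}\,,\qquad
\Lambda(a,b,f)=\int_\T a\,[b,f]\,.
\]
If both entries of a bracket are vectors, we sum over their components. Two
integrations by parts show that $\Lambda$ is symmetric in its three scalar
arguments, a familiar fact in plate theory \cite{Ci}.

\begin{lemma}\label{tri}
For every $\beta\in(1/3,1)$,
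\begin{equation}\label{triest}
|\Lambda(a,b,f)|\leq C\|a\|_{C^{1,\beta}}\|b\|_{H^{4/3}}\|f\|_{H^{4/3}}\,.
\end{equation}
In particular, $\Lambda$ extends by mollification to a symmetric trilinear form
on $C^{1,\beta}(\T)$. For $\chi\in C^3$,
\begin{equation}\label{comm}
\Lambda(a,\chi b,f)-\Lambda(\chi a,b,f)=\int_\T q(a,b,f)\,,
\end{equation}
where $q$ is trilinear in the values and first derivatives of $a,b,f$, and its
coefficients are linear in the derivatives of $\chi$ of order at most three.
\end{lemma}

\begin{proof}
Let $a^s=e^{s\Delta}a$, and likewise for $b,f$. By symmetry we can always place
the differentiated function in the first slot of $\Lambda$. Hence, for
$0<s\leq1$,
\begin{align*}
\Big|\frac{d}{ds}\Lambda(a^s,b^s,f^s)\Big|
&\leq C\|D^2a^s\|_{L^\infty}\|D^2b^s\|_{L^2}\|D^2f^s\|_{L^2}\\
&\leq Cs^{\frac{\beta-1}{2}-\frac23}
\|a\|_{C^{1,\beta}}\|b\|_{H^{4/3}}\|f\|_{H^{4/3}}\,.
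\end{align*}
The exponent exceeds $-1$, and the value at $s=1$ is bounded by the same
norms. This proves \eqref{triest}. Mollifications of a $C^{1,\beta}$ function
converge in $C^{1,\beta'}\subset H^{4/3}$ for $1/3<\beta'<\beta$, which gives
the extension. For \eqref{comm}, we write
\[
[\chi b,f]_{ij}-\chi[b,f]_{ij}
=2\chi_i(b_if_{jj}-b_jf_{ij})+2\chi_j(b_jf_{ii}-b_if_{ij})+b[\chi,f]_{ij}
\]
and note that $b_if_{jj}-b_jf_{ij}=\partial_j(b_if_j)-\partial_i(b_jf_j)$. After
multiplication by $a$, one integration by parts removes all second derivatives
of $f$.
\end{proof}

\noindent
{\bf Rescaling.} We need a quantitative version of regularity.

\begin{definition}
Let $\Gamma\geq1$. We say that $u_{t_0}$ is \emph{$\Gamma$-regular} on
$B_r(x_0)$ if it is smooth there, $|\nabla^kA|\leq\Gamma r^{-k}$ for
$0\leq k\leq m$, and its principal curvatures at $x_0$ can be numbered so that
\[
\kappa_1\kappa_2\geq\Gamma^{-1}\quad(n=2)\,,\qquad
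|\kappa_1\kappa_2\kappa_3|\geq\Gamma^{-1}\quad(n\geq3)\,.
\]
\end{definition}

Assume this from now on. Until the end of Section \ref{short}, constants may
also depend on $\Gamma$, but not on $x_0,t_0,r$. After composing $u_t$ with a
Lipschitz family of rigid motions, we may suppose that $u_t(x_0)=0$ and that
$du_t(x_0)$ is independent of $t$, with image $\R^n\times\{0\}$. We use the
first $n$ components $X$ of $u_{t_0}$ as coordinates for $|X|\leq cr$. This
change of coordinates and its inverse are bounded in $C^2$, so the bounds on the
bending persist. After a rotation, $u_{t_0}=(X,F(X))$ with
\[
F(0)=0\,,\quad DF(0)=0\,,\quad D^2F(0)=\operatorname{diag}(\kappa_i)\,,\quad
|D^{k+2}F|\leq Cr^{-k}\quad(k\leq m)\,.
\]
Let $\e_0>0$ be a small constant, to be chosen later. Put $\rho=\e_0r$ and
$\theta=\e_0\rho^{1-\alpha}$, and define $Y=(Y',Y^{n+1})\in\R^n\times\R$ by
\[
u_{t_0+\theta t}(\rho x)=(\rho x,0)+\rho^2Y(x,t)\,,\qquad x\in B_1\,.
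\]
Here $t$ ranges over $J=\{t\in[-1,1]:t_0+\theta t\in[0,1]\}$. Let
$P=(0,\frac12\sum_i\kappa_ix_i^2)$. Since $Y$ and $DY$ vanish at $x=0$,
\begin{equation}\label{small}
\|Y(0)-P\|_{H^m(B_1)}+\nn{Y-Y(0)}_{C^{1,\alpha}(B_1)}\leq C\e_0\,,
\end{equation}
where $Y(t)$ stands for $Y(\cdot,t)$.

\medskip\noindent
{\bf An elliptic system.} We choose bounded $c_{ij}$ such that
\[
\sigma_i:=2\sum_{j\neq i}c_{ij}\kappa_j\geq c\qquad\text{for all }i\,.
\]
For $n=2$, take $c_{12}=\pm1$. For $n\geq3$ we can achieve $\sigma_i=1$. Indeed,
for $i>3$ let $c_{i1}=1/(2\kappa_1)$ and $c_{ij}=0$ for $j\neq1$. The remaining
three equations form a linear system for $2c_{12},2c_{13},2c_{23}$ with
determinant $-2\kappa_1\kappa_2\kappa_3$. With
$L=\sum_i\sigma_i\partial_{ii}$ we have $2[P,z]=Lz^{n+1}$.

For vector valued $a,b$ and $1\leq k\leq n$, let
\begin{align*}
\{a,b\}_k&=\tfrac12(\partial_ka\cdot Lb+\partial_kb\cdot La)\\
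&=\tfrac12\sum_i\sigma_i\big(\partial_i(\partial_ia\cdot\partial_kb
+\partial_ka\cdot\partial_ib)-\partial_k(\partial_ia\cdot\partial_ib)\big)\,,
\end{align*}
and define
\[
\cQ(a,b)=\big(\rho\{a,b\},[a,b]\big)\,,\qquad \cS(Y)=(LY',0)+\cQ(Y,Y)\,.
\]
The immersions $u_t$ all induce the same metric. Thus
$e=2\sym DY'+\rho\,DY^TDY$ is independent of $t$. In the sense of distributions,
\begin{align*}
\sum_i\sigma_i\big(\partial_ie_{ik}-\tfrac12\partial_ke_{ii}\big)
&=LY^k+\rho\{Y,Y\}_k\,,\\
\sum_{i<j}c_{ij}\big(2\partial_{ij}e_{ij}-\partial_{ii}e_{jj}
-\partial_{jj}e_{ii}\big)&=\rho[Y,Y]\,.
\end{align*}
We conclude that
\begin{equation}\label{system}
\cS(Y(t))=\cS(Y(0))\quad\text{in }B_1\text{ for all }t\in J\,.
\end{equation}
The linearization of $\cS$ at $y\in H^m$ is
$\cL_yz=(Lz',0)+2\cQ(y,z)$. The difference $\cL_y-L$ is a differential operator
of second order. Its coefficients depend affinely on $y$ and are bounded in
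$H^{m-2}$ by $C(\rho+\|y-P\|_{H^m})$.

\section{Regularity for short times}\label{short}

In this section we prove

\begin{prop}\label{shortprop}
For every $\Gamma$ there is $c>0$ with the following property. If $u_{t_0}$ is
$\Gamma$-regular on $B_r(x_0)$, then all points of $B_{cr}(x_0)$ are regular
points of $u_t$ for $|t-t_0|\leq cr^{1-\alpha}$. On this time interval,
$t\mapsto u_t$ is Lipschitz with values in $H^m(B_{cr}(x_0))$.
\end{prop}

The obstacle is that $C^{1,\alpha}$ is too weak a norm for $\cQ$ to be a
perturbation of $L$, so elliptic theory does not apply to $Y$ directly. The
argument has three steps.
\begin{enumerate}
\item Given an $H^m$ solution close to $Y$, we find another one whose distance
from $Y$ in $L^2$ is quadratically small (Lemma \ref{recenter}).
\item A local energy identity transfers part of this gain to $H^1$ (Lemma
\ref{energy}). This is where $\alpha>1/3$ is used.
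\item The two steps give a superlinear recursion on shrinking balls, as in De
Giorgi's method. Its limit shows that $Y$ itself is an $H^m$ solution.
\end{enumerate}

Let $\eta>0$ be a sufficiently small constant, and let $\e_0\leq\eta$. Below,
$\frac12\leq R-d<R\leq1$, and $C_d$ denotes any constant of the form $Cd^{-C}$.

\begin{definition}
A \emph{reference solution} on $B_R$ is a path $y:J\to H^m(B_R,\R^{n+1})$ with
\[
y(0)=Y(0)\,,\qquad\cS(y(t))=\cS(Y(0))\,,\qquad\nn{y-P}_{H^m(B_R)}\leq\eta\,.
\]
To such a path we associate $z=Y-y$ and the numbers
\[
N=\sup_t\|z\|_{H^1(B_R)}\,,\qquad\delta=\nn{z}_{L^2(B_R)}\,,\qquad
\e=\nn{z}_{C^{1,\beta}(B_R)}\,.
\]
\end{definition}

Clearly $N\leq C\e$. By eq.~\eqref{system},
\begin{equation}\label{zeq}
\cL_yz+\cQ(z,z)=0\,,\qquad z(0)=0\,.
\end{equation}
Being Lipschitz in Hilbert spaces, $y$ and $z$ are differentiable for almost
every $t$ in $H^m$ and $L^2$, respectively. The difference quotients of $z$ are
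bounded in $C^{1,\alpha}$, so at these times they also converge in $C^{1,\beta}$.

\begin{lemma}\label{recenter}
Let $y$ be a reference solution on $B_R$ with $C_d\e\leq1$, for a sufficiently
large $C_d$. Then there is a path $\zeta$ in $H^m(\T)$ with $\zeta(0)=0$ and
$\cS(y+\zeta)=\cS(y)$ in $B_{R-d}$, such that
\[
\sup_t\|\zeta\|_{H^m}\leq C_dN\,,\qquad\nn{\zeta}_{H^m}\leq C_d\e\,,\qquad
\nn{z-\zeta}_{L^2(B_{R-d})}\leq C_d\e N\,.
\]
\end{lemma}

\begin{proof}
Fix a smooth $V\geq0$ on $\T$ that vanishes on $B_1$, but not identically. Then
$L-V:H^{j+2}\to H^j$ is an isomorphism for all $j$. Extend the coefficients of
$\cL_y-L$ from $B_R$ to $\T$ by a bounded linear extension operator, and add
$L-V$. This gives an operator $\cL$ on $\T$ that equals $\cL_y$ in $B_R$.
Multiplication by $H^{m-2}$ functions is bounded on $H^j$ for
$-2\leq j\leq m-2$. For these $j$ and small $\eta$, the Neumann series shows that
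$G=\cL^{-1}:H^j\to H^{j+2}$ is bounded and Lipschitz in $t$, with uniform
constants.

Take a cutoff function $\chi$ supported in $B_R$ with $\chi=1$ on $B_{R-d/2}$.
By eq.~\eqref{zeq},
\begin{equation}\label{split}
\chi z=h-G\big(\chi\cQ(z,z)\big)\,,\qquad h=G(\cL\chi-\chi\cL)z\,.
\end{equation}
The distribution $\cQ(z,z)$ consists of derivatives of order at most two of
quadratic expressions in $Dz$. Therefore
\begin{equation}\label{rough}
\nn{G(\chi\cQ(z,z))}_{L^2}\leq C_d\e N\,.
\end{equation}
The commutator in \eqref{split} has order one and vanishes on $B_{R-d/2}$. Thus
$\cL h=0$ there, $\sup_t\|h\|_{H^2}\leq C_dN$, and $\nn{h}_{H^2}\leq C_d\e$.

If $\chi_1$ is a cutoff function supported where $\cL h=0$, then
$\chi_1h=G(\cL\chi_1-\chi_1\cL)h$, which gains one derivative. After $m-2$ such
steps we obtain $\tilde h$ with $\tilde h=h$ on $B_{R-d}$ and
\[
\sup_t\|\tilde h\|_{H^m}\leq C_dN\,,\qquad\nn{\tilde h}_{H^m}\leq C_d\e\,.
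\]
The map $\cQ:H^m\times H^m\to H^{m-2}$ is bounded. By the contraction principle,
\[
\zeta=\tilde h-G\cQ(\zeta,\zeta)
\]
has a solution with $\|\zeta(t)\|_{H^m}\leq2\|\tilde h(t)\|_{H^m}$. In
particular, $\zeta(0)=0$. Comparing two times, we get first
$\nn{\zeta}_{H^m}\leq C_d\e$ and then $\nn{\zeta-\tilde h}_{H^m}\leq C_d\e N$.
In $B_{R-d}$ we have $\cL_y\zeta+\cQ(\zeta,\zeta)=0$, which is the required
equation. The last estimate follows from \eqref{split} and \eqref{rough}.
\end{proof}

\begin{lemma}\label{energy}
Let $y$ be a reference solution on $B_R$ with $\e\leq1$. Then
\[
\sup_t\|z\|^2_{H^1(B_{R-d})}\leq C_dN(\delta+\e N)\,.
\]
\end{lemma}

\begin{proof}
Set $\omega=\delta+\e N$. Let $\tau_k=e_k+\rho\,\partial_ky$, where the $e_k$ are
the standard basis vectors. Let $O$ be the orthogonal matrix obtained from
$\tau_1,\dots,\tau_n,e_{n+1}$ by the Gram--Schmidt process. Then
$\nn{O-{\rm Id}}_{C^5}\leq C\rho$. With $\chi$ as in the previous proof, define
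\[
w=(\xi,\varphi)=\chi\,O^Tz\,,\qquad\xi\in\R^n\,,\quad\varphi\in\R\,,
\]
and extend $w$ by zero to $\T$. We have
\begin{equation}\label{wbounds}
\sup_t\|w\|_{H^1}\leq C_dN\,,\qquad\nn{w}_{L^2}\leq C_d\delta\,,\qquad
\nn{w}_{C^{1,\beta}}\leq C_d\e\,.
\end{equation}

\emph{The tangential part.} The first $n$ equations in \eqref{zeq} read
\[
\tau_k\cdot Lz=-\rho\,\partial_kz\cdot Ly-\rho\{z,z\}_k\,.
\]
Each component of $\xi$ is a linear combination of the functions
$\chi\,\tau_k\cdot z$. It follows that
\[
(L-1)\xi=f_0+\sum_i\partial_if_i\,,
\]
where every $f_i$ is the sum of a linear expression in $z$ and a quadratic
expression in $Dz$. Their coefficients are supported in
$\operatorname{supp}\chi$, and their norms $\nn{\cdot}_{C^1}$ are at most $C_d$.
Hence $\nn{f_i}_{L^2}\leq C_d\omega$. Moreover,
\[
|(Dz\otimes Dz)(x)-(Dz\otimes Dz)(x')|
\leq C\e|x-x'|^\beta\big(|Dz(x)|+|Dz(x')|\big)\,.
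\]
We insert this in the Gagliardo seminorm of $H^{1/3}$. Since $\beta>1/3$, we
obtain $\|f_i\|_{H^{1/3}}\leq C_dN$. Inverting $L-1$ on $\T$ gives
\begin{equation}\label{xi}
\nn{\xi}_{H^1}\leq C_d\omega\,,\qquad\sup_t\|\xi\|_{H^{4/3}}\leq C_dN\,.
\end{equation}

\emph{The normal part.} The last equation in \eqref{zeq} is $2[y,z]+[z,z]=0$.
In $B_{R-d/2}$ we have $z=Ow$, and so
\[
2[y,z]=T:D^2\varphi+S:D^2\xi+\text{terms linear in }w,Dw\,.
\]
Here $\nn{T}_{C^2}+\nn{S}_{C^2}\leq C$. The symmetric matrix $T$ differs from
$\operatorname{diag}(\sigma_i)$ by at most $C\eta$, so $T\geq c\,{\rm Id}$.

Let $0\leq\psi\leq1$ be a cutoff function supported in $B_{R-d/2}$ with $\psi=1$
on $B_{R-d}$. We test the equation with $\psi a$. In the linear part we
integrate by parts once. In the quadratic part we use \eqref{comm} to move the
entries of $O$ into the first slot of $\Lambda$, where they disappear because
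$O^TO={\rm Id}$. The result is
\begin{align}
\Lambda(\psi a,\varphi,\varphi)+\Lambda(\psi a,\xi,\xi)
={}&\int\psi\,T(Da,D\varphi)+\int\psi\,S(Da,D\xi)\nonumber\\
&+\int a\,b(w)+\int q(a,w,w)\,.\label{weak}
\end{align}
Here $b$ is linear and $q$ is trilinear in the values and first derivatives of
the arguments. The coefficients of $b$ are bounded by $C_d$ in
$\nn{\cdot}_{C^1}$, and those of $q$ in $\nn{\cdot}_{C^0}$. By Lemma \ref{tri},
eq.~\eqref{weak} holds for all $a\in C^{1,\beta}$, and for almost every $t$ it
may be differentiated in time with $a$ fixed.

We write $\simeq$ for equality up to an error of size $C_dN\omega$. Put
$a=\dot\varphi$ in eq.~\eqref{weak}, and $a=\varphi$ in its time derivative. By
\eqref{wbounds}, the terms coming from $q$ are bounded by $C_d\e N^2$. Those
coming from $b$ are bounded by $C_d\delta N$; in $\int\varphi\,b(\dot w)$ we
first move the derivative onto $\varphi$. By \eqref{xi},
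\begin{equation}\label{Sterms}
\int\psi\,S(D\varphi,D\dot\xi)\simeq0\,,\qquad
\int\psi\,\dot S(D\varphi,D\xi)\simeq0\,.
\end{equation}
By \eqref{triest} and \eqref{xi},
\begin{equation}\label{Lterms}
\Lambda(\psi\varphi,\xi,\xi)\simeq0\,,\qquad
\Lambda(\psi\dot\varphi,\xi,\xi)\simeq0\,.
\end{equation}
We are left with
\begin{align*}
\Lambda(\psi\dot\varphi,\varphi,\varphi)
&\simeq\int\psi\,T(D\dot\varphi,D\varphi)+\int\psi\,S(D\dot\varphi,D\xi)\,,\\
2\Lambda(\psi\varphi,\dot\varphi,\varphi)+2\Lambda(\psi\varphi,\dot\xi,\xi)
&\simeq\int\psi\,T(D\dot\varphi,D\varphi)+\int\psi\,\dot T(D\varphi,D\varphi)\,.
\end{align*}
Symmetry and \eqref{comm} give
$\Lambda(\psi\dot\varphi,\varphi,\varphi)\simeq
\Lambda(\psi\varphi,\dot\varphi,\varphi)$. These terms therefore cancel when we
subtract the second relation from twice the first:
\begin{equation}\label{cancel}
\int\psi\,T(D\dot\varphi,D\varphi)+2\int\psi\,S(D\dot\varphi,D\xi)
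+2\Lambda(\psi\varphi,\dot\xi,\xi)\simeq\int\psi\,\dot T(D\varphi,D\varphi)\,.
\end{equation}
Consider the Lipschitz functions of time
\[
E_0=\frac12\int\psi\,T(D\varphi,D\varphi)\,,\qquad
E_1=2\int\psi\,S(D\varphi,D\xi)+\Lambda(\psi\varphi,\xi,\xi)\,.
\]
By \eqref{Sterms}, \eqref{Lterms} and \eqref{cancel},
\[
\frac{d}{dt}(E_0+E_1)\simeq\frac32\int\psi\,\dot T(D\varphi,D\varphi)\,.
\]
The modulus of the right hand side is at most $CE_0$, with $C$ independent of
$d$. Also $E_1\simeq0$, and $E_0,E_1$ vanish at $t=0$. Gronwall's inequality
yields $E_0\leq C_dN\omega$ on $J$. Finally,
$\|\xi\|^2_{H^1}\leq C_dN\omega$ by \eqref{xi}, and
$\|z\|^2_{L^2}\leq N\delta$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shortprop}]
Let $R_k=\frac12+2^{-k-1}$. We construct reference solutions $y_k$ on
$B_{R_k}$, starting from the constant path $y_0=Y(0)$. Denote the associated
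quantities by $z_k,N_k,\delta_k,\e_k$, and let $X_k=N_k^2+\delta_k^2$. By
\eqref{small}, $X_0\leq C\e_0^2$. For every reference solution,
$\nn{z_k}_{C^{1,\alpha}}\leq C$. Interpolation between $L^2$ and
$C^{1,\alpha}$ therefore gives $\vartheta=\vartheta(n,\alpha,\beta)>0$ with
\[
\e_k\leq CX_k^{\vartheta}\,.
\]
Apply Lemma \ref{recenter} with $d=2^{-k-3}$, and set $y_{k+1}=y_k+\zeta$. On
$B_{R_k-d}$, the quantities associated with $y_{k+1}$ satisfy $N\leq C_dN_k$,
$\e\leq C_d\e_k$ and $\delta\leq C_d\e_kN_k$. Lemma \ref{energy} then gives
$X_{k+1}\leq C_d\e_kN_k^2$. Hence there is $C_1\geq1$ such that
\begin{equation}\label{rec}
\nn{y_{k+1}-y_k}_{H^m}\leq C_1^{k+1}X_k^\vartheta\,,\qquad
X_{k+1}\leq C_1^{k+1}X_k^{1+\vartheta}\,.
\end{equation}
After increasing $C_1$, the hypotheses of both lemmas hold at step $k$ provided
that $\|Y(0)-P\|_{H^m}\leq\eta/2$ and
$\sum_{j\leq k}C_1^{j+1}X_j^\vartheta\leq\eta/2$. If $\e_0$ is small,
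\eqref{rec} shows by induction that
\[
X_k^\vartheta\leq(2C_1)^{-k}X_0^\vartheta\,,
\]
and that these conditions hold for all $k$.

Thus $y_k$ converges in $\nn{\cdot}_{H^m(B_{1/2})}$, and its limit is $Y$
because $X_k\to0$. Now $Y(t)\in C^6(B_{1/2})$ solves the system
\eqref{system}, which has a smooth right hand side and is elliptic at $Y(t)$.
Hence $Y(t)$ is smooth. For small $\e_0$, all points of this ball are regular
for $u_{t_0}$, by \eqref{small}. They are then regular at the other times as
well. For $n=2$ this is because $K$ is intrinsic. For $n\geq3$ it follows from
the Beez--Killing theorem \cite[Chapter VII, \S6]{KN}: two smooth isometric
immersions of a connected $n$-manifold into $\R^{n+1}$ are congruent if the
second fundamental form of one of them has rank at least three everywhere.
Undoing the scaling completes the proof.
\end{proof}

\section{Growth of the curvature}\label{growth}

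For $n=2$, the constant $\Gamma$ could deteriorate along the bending. To control
it we use the following standard result on the Monge--Amp\`ere equation.

\begin{theorem}[\cite{Ca}; see also {\cite[Chapter 4]{Fi}}]\label{caff}
Let $\Omega\subset\R^2$ be an open convex set that contains a disc of radius
$1$ and is contained in a disc of radius $2$. Let $F\in C(\overline\Omega)$ be
convex and constant on $\partial\Omega$, with $\det D^2F=f$,
$f\geq\lambda^{-1}$ and $\|f\|_{C^{0,\alpha}}\leq\lambda$. Then there are
$c,C>0$, depending only on $\lambda$ and $\alpha$, such that the disc of radius
$c$ about the minimum point of $F$ lies in $\Omega$, and
$\|D^2F\|_{C^{0,\alpha}}\leq C$ on this disc.
\end{theorem}

The point of the next lemma is that its first constant does not depend on the
size of $A$. As in \cite{CG}, we study the linearized equation on a sublevel set
of the solution.

\begin{lemma}\label{curv}
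Let $n=2$ and $K>0$ on $M_0$. Suppose that $u_t$ is smooth on $B_r(x_0)$, and
let $H=|\operatorname{tr}A(x_0)|$.
\begin{itemize}
\item[(i)] If the bending is differentiable at time $t$ with values in
$C^3_{\rm loc}(B_r(x_0))$, then $|\dot H|\leq Cr^{\alpha-1}H$.
\item[(ii)] If $H\leq H_0$, then $u_t$ is $\Gamma$-regular on $B_{cr}(x_0)$,
where $c$ and $\Gamma$ depend only on $H_0$ and the fixed data.
\end{itemize}
\end{lemma}

\begin{proof}
Choose Euclidean coordinates with $u_t(x_0)=0$, $\nu(x_0)=e_3$ and $A>0$. By the
uniform $C^{1,\alpha}$ bound, the first two components $X$ of $u_t$ map a
neighbourhood of $x_0$ in $B_r(x_0)$ diffeomorphically onto $B_{r/2}$. This map
and its inverse are bounded in $C^{1,\alpha}$. In these coordinates
$u_t=(X,F(X))$, where $F$ is smooth and strictly convex, has its minimum at
$0$, and satisfies
\[
\det D^2F=f:=K(1+|DF|^2)^2\,,\qquad f\geq c\,,\qquad\|f\|_{C^{0,\alpha}}\leq C\,.
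\]
The convex set $\{F<\min_{\partial B_{r/4}}F\}$ contains $0$, lies in $B_{r/4}$,
and touches $\partial B_{r/4}$. By John's lemma, it contains an ellipse and is
contained in the concentric ellipse of twice the size. The semi-axes $a\geq b$
of the smaller ellipse satisfy $r/16\leq a\leq r/4$. We align the coordinates
with them and apply Theorem \ref{caff} to
\[
\tilde F(x)=\frac{F(ax_1,bx_2)}{ab}\,.
\]
On a disc $B_c$, the Hessian $D^2\tilde F$ is bounded in $C^{0,\alpha}$. By the
equation, it is also uniformly positive definite there.

(i) Let $\zeta=\dot u\cdot e_3$. Differentiating the isometry condition gives
$\sym(D\dot u'+DF\otimes D\zeta)=0$, where $u'=(u^1,u^2)$. Hence
$[F,\zeta]_{12}=0$. Define $\tilde\zeta$ by the same rescaling as $\tilde F$, and
let $p=\partial_2\tilde\zeta$. Then
\begin{equation}\label{z11}
\tilde\zeta_{11}=\frac{2\tilde F_{12}\,p_1-\tilde F_{11}\,p_2}{\tilde F_{22}}\,,
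\qquad
p_{11}+\partial_2\Big(\frac{\tilde F_{11}\,p_2-2\tilde F_{12}\,p_1}
{\tilde F_{22}}\Big)=0\,.
\end{equation}
The second equation is uniformly elliptic, in divergence form, and has
coefficients bounded in $C^{0,\alpha}$. The interior gradient estimate
\cite[Theorem 8.32]{GT} gives
\[
|Dp(0)|\leq C\operatorname*{osc}_{B_c}p
\leq\frac Ca\operatorname*{osc}_{B_{r/4}}\partial_2\zeta\leq Cr^{\alpha-1}\,.
\]
Only the long axis $a$ enters here. By the first equation in \eqref{z11}, all of
$D^2\tilde\zeta(0)$ obeys the same bound. Undoing the linear change of
variables, we obtain
\[
\pm D^2\zeta(0)\leq Cr^{\alpha-1}D^2F(0)
\]
as quadratic forms. At $X=0$ the metric is the identity and the Christoffel
symbols vanish. Also $\dot\nu\cdot\nabla^2u=0$, since $\nabla^2u=A\nu$. Hence
$A=D^2F(0)$ and $\dot A=D^2\zeta(0)$ at $x_0$, and we take traces.

(ii) We have $H\geq F_{22}(0)\geq ca/b$, so $b$ is comparable to $r$. Thus $A$
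is bounded and uniformly positive on $B_{cr}(x_0)$, with H\"older seminorm at
most $Cr^{-\alpha}$. The height $v=u_t\cdot e_3$ satisfies
\begin{equation}\label{darboux}
\nabla^2v=\sqrt{1-|\nabla v|^2}\,A\,,\qquad
\det\nolimits_g\nabla^2v=K(1-|\nabla v|^2)\,.
\end{equation}
In normal coordinates, $r^{-2}v(r\,\cdot)$ is therefore bounded in
$C^{2,\alpha}$ on a fixed disc, and it solves a uniformly elliptic equation with
uniformly smooth data. Interior Schauder estimates bound all its derivatives on
a smaller disc. This is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R$ be the set of pairs $(x,t)$ such that $x$ is a regular point of
$u_t$. Near a regular point, $u_t$ is $\Gamma$-regular for some $\Gamma$. By
Proposition \ref{shortprop}, $\mathcal R$ is open in $M\times[0,1]$, and locally
in $\mathcal R$ the bending is Lipschitz with values in $H^m$.

We may restrict and reverse time. So it suffices to show that
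$(x_*,0)\in\mathcal R$ implies $(x_*,1)\in\mathcal R$. Choose $R>0$ such that
$M_0=\overline{B_{2R}(x_*)}$ is compact and consists of regular points of $u_0$.
Suppose that the compact set
\[
\{(x,t):0\leq t\leq1\,,\ \operatorname{dist}(x,x_*)\leq R(2-t)\}
\]
is not contained in $\mathcal R$. Among its points outside $\mathcal R$, choose
$(x_0,t_1)$ with $t_1$ minimal. Then $t_1>0$. For $t<t_1$, all points of
$B_{r(t)}(x_0)$ are regular for $u_t$, where $r(t)=R(t_1-t)$.

We claim that for $t<t_1$ close to $t_1$, $u_t$ is $\Gamma$-regular on
$B_{cr(t)}(x_0)$, with $c$ and $\Gamma$ independent of $t$. If $n\geq3$, then
$u_t$ is congruent to $u_0$ on $B_{r(t)}(x_0)$ by the Beez--Killing theorem, and
the claim follows. If $n=2$, then $H$ is locally Lipschitz on $[0,t_1)$. By a
countable covering of $\mathcal R$, the hypothesis of Lemma \ref{curv}(i) holds
for almost every $t<t_1$ close to $t_1$. Hence
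\[
\Big|\frac{d}{dt}\log H\Big|\leq CR^{\alpha-1}(t_1-t)^{\alpha-1}\,.
\]
The right hand side is integrable. So $H$ stays bounded as $t\to t_1$, and the
claim follows from Lemma \ref{curv}(ii).

Proposition \ref{shortprop} now shows that $(x_0,s)\in\mathcal R$ whenever
$|s-t|\leq c(t_1-t)^{1-\alpha}$. For $t$ close to $t_1$ this includes $s=t_1$, a
contradiction.
\end{proof}

\section{Optimality of the exponent}\label{optimal}

\begin{prop}\label{sharp}
Let $n=2$ and $0<\alpha<1/3$. Let $u_0$ be a smooth isometric immersion, and let
$K(x_0)>0$. Then $u_0$ has a bending of class $C^{1,\alpha}$, equal to $u_0$
outside a prescribed neighbourhood of $x_0$, such that no $u_t$ with $t>0$ is
smooth.
\end{prop}

The next lemma is a version of the stage of Cao, Hirsch and Inauen \cite{CHI},
which uses an iteration due to K\"all\'en \cite{Ka}. The passage from the lemma
to immersions follows the idea of \cite{IL}. We give the proofs because we need
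complex data: the bounds in time will come from Cauchy's estimates. Dot products
are extended bilinearly to complex vectors.

\begin{lemma}\label{stage}
There are a positive definite $G_*\in\R^{2\times2}$ and $\eta_*>0$ with the
following property. Let $N\geq2$ be an integer. Let $G,B$ be complex symmetric
matrix fields on an open subset of $\R^2$, with $|G-G_*|\leq\eta_*$ and
$|D^jG|+|D^jB|\leq C_j$ for all $j\geq0$. Then for $\mu\geq\mu_0$ there are a
smooth function $v$ and a smooth vector field $w$ with
\begin{gather*}
|Dv\otimes Dv-2vB+2\sym Dw-G|\leq C\mu^{-N}\,,\\
|v|+|Dv|\leq C\,,\qquad|D^2v|\leq C\mu^{N+1}\,,\qquad\|w\|_{C^2}\leq C(\mu)\,.
\end{gather*}
Here $\mu_0$ and $C$ depend only on $N$ and the $C_j$, and $C(\mu)$ also on
$\mu$. The values of $v,w$ at a point are holomorphic functions of finitely many
derivatives of $G,B$ at that point, and they are real for real data.
\end{lemma}

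\begin{proof}
Let $k_1=(1,0)$, $k_2=(2,1)$, $k_3=(0,1)$, and write
$G=\sum_jl_j(G)\,k_j\otimes k_j$. We take $l_1(G_*)=l_2(G_*)=1$ and
$l_3(G_*)=\gamma$, a large numerical constant. Starting from $G^0=G$, define
\[
a_j^i=\sqrt{l_j(G^i)}\quad(j=1,2)\,,\qquad
G^{i+1}=G-\mu^{-2}\sum_{j\leq2}Da_j^i\otimes Da_j^i\,.
\]
By induction, $G^{i+1}-G^i$ and its derivatives are $O(\mu^{-2i-2})$. Let
\[
v^1=\frac{\sqrt2}{\mu}\sum_{j\leq2}a_j^N\sin(\mu k_j\cdot x)\,.
\]
Separating the non-oscillating terms, we find
\[
Dv^1\otimes Dv^1-2v^1B=G-l_3(G^N)\,k_3\otimes k_3+E+O(\mu^{-N})\,.
\]
Here $E$ is a finite sum of terms $fe^{{\rm i}\mu k\cdot x}$ with
$k\in\mathbb Z^2$ and first component $k^1\neq0$. The amplitudes $f$ have
bounded derivatives, and for large $\mu$ they are bounded by a numerical
constant. On such terms define
\[
I\big(fe^{{\rm i}\mu k\cdot x}\big)
=e^{{\rm i}\mu k\cdot x}\sum_{j=0}^{N-1}(-1)^j({\rm i}\mu k^1)^{-j-1}
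\partial_1^jf\,.
\]
Then $\partial_1I$ is the identity up to $O(\mu^{-N})$. The vector field with
components $w^1_1=-\frac12IE_{11}$ and $w^1_2=-I(E_{12}+\partial_2w^1_1)$
satisfies
\[
E+2\sym Dw^1=p\,k_3\otimes k_3+O(\mu^{-N})\,,\qquad
p=E_{22}+2\partial_2w^1_2\,.
\]
We have $|D^jp|\leq C\mu^j$. For large $\mu$, $|p|$ is bounded by a numerical
constant independent of $\gamma$. Thus $b=\sqrt{l_3(G^N)-p}$ is well defined for
large $\gamma$, and $|D^jb|\leq C\mu^j$. With $\lambda=\mu^{N+1}$, put
\[
v^2=\frac{\sqrt2}{\lambda}\,b\sin(\lambda x_2)\,,\qquad
w^2=-v^2Dv^1-\frac{b^2}{4\lambda}\sin(2\lambda x_2)\,k_3\,.
\]
Direct differentiation gives
\[
2\sym(Dv^1\otimes Dv^2)+Dv^2\otimes Dv^2-2v^2B+2\sym Dw^2
=b^2k_3\otimes k_3+O(\mu/\lambda)\,.
\]
So $v=v^1+v^2$ and $w=w^1+w^2$ have the stated properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\nu,A$ refer to $u_0$, with $A(x_0)>0$. Choose a chart with $x_0=0$ and
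$2A(0)=G_*$. Choose $r$ so small that $|2A-G_*|\leq\eta_*/2$, $A>0$ and
$\nu\cdot\nu(0)>1/2$ on $B_{2r}$. Write $g(y)=Dy^TDy$. Fix $N$ with
$\alpha<(N-1)/(3N+3)$, and set
\[
\delta_q=\mu^{-(N-1)q}\,,\quad\lambda_q=\mu^{(N+2)q}\,,\quad
\ell_q=\delta_q^{1/2}/\lambda_q\,,\quad r_q=r(1-1/q)\,.
\]
We will choose a small $\e$, then a large $\mu$, and then a large $p_0$. For
$q\geq p_0$, take cutoff functions $\theta_q$ supported in $B_{r_q}$, equal to
one near $\overline B_{r_{q-1}+\ell_q}$, with $|D^j\theta_q|\leq Cq^{2j}$ for
$j\leq2$.

Let $p\geq p_0$ and $s\in\mathbb C$, $|s|<2$. Starting from $z_p=0$, we construct
smooth maps $z_q$, $q\geq p$, supported in $\overline B_{r_{q-1}}$, with
\begin{equation}\label{ind}
\|z_q\|_{C^1}\leq\e\,,\qquad|D^2z_q|\leq\e\lambda_q\,,\qquad
|g(u_0+z_q)-g|\leq\e\delta_q\,.
\end{equation}
Given $z_q$, drop the index from $\delta,\lambda,\ell$. Let $\theta=s\theta_p$ if
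$q=p$, and $\theta=\theta_q$ otherwise. Let $y$ be the sum of $u_0$ and the
mollification of $z_q$ at scale $\ell$ with a radial kernel. Near every point,
either $\theta\equiv1$ or $y\equiv u_0$. The commutator estimate of \cite{CDS},
\[
|D^j((ab)_\ell-a_\ell b_\ell)|\leq C_j\ell^{2-j}\|Da\|_\infty\|Db\|_\infty\,,
\]
together with \eqref{ind} and $\e\lambda\geq1$, gives
\[
|D^j(g(y)-g)|\leq C_j\e\delta\ell^{-j}\,,\qquad
|D^{j+2}y|\leq C_j\lambda\ell^{-j}\,.
\]
Let $\nu_y=\partial_1y\times\partial_2y/\sqrt{\det g(y)}$ and
$A_y=\nu_y\cdot D^2y$. For small $\e$, Lemma \ref{stage} applies in the variable
$x/\ell$ to
\[
G=\delta^{-1}(g-g(y))-2\sym(Dy^TD\nu)=2A+O(\e)\,,\qquad B=A_y/\lambda\,,
\]
with constants independent of $\mu,p,q,s$. Define
\begin{gather*}
V=\delta^{1/2}\ell\,v(\cdot/\ell)\,,\qquad W=\delta\ell\,w(\cdot/\ell)\,,\qquad
Z=Dy\,g(y)^{-1}W\,,\\
u_0+z_{q+1}=y+\theta V\nu_y+\theta^2(Z+\delta\nu)\,.
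\end{gather*}
In what follows, $O$ and $o$ refer to $q\to\infty$ with $\mu$ fixed, uniformly in
$p$ and $s$. The derivative of the perturbation of $y$ is
$\theta\nu_y\otimes DV+O(q^2\delta)$. We have $Dy^T\nu_y=0$ and $Dy^TZ=W$, and
$Dy^T\nu=0$ wherever $D\theta\neq0$. Hence
\begin{align*}
g(u_0+z_{q+1})={}&g(y)+\theta^2(DV\otimes DV+2\sym DW)-2\theta VA_y\\
&+2\delta\theta^2\sym(Dy^TD\nu)+o(\delta)\,.
\end{align*}
Where $\theta\neq1$, we have $g(y)=g$ and $|VA_y|\leq C\delta/\lambda$. By Lemma
\ref{stage} and the definition of $G$, it follows that
\[
|g(u_0+z_{q+1})-g|\leq C\mu^{-N}\delta+o(\delta)\,.
\]
The product rule also gives, for large $p_0$,
\begin{equation}\label{incr}
\begin{gathered}
|z_{q+1}-z_q-\delta\theta^2\nu|\leq C\delta/\lambda\,,\qquad
\|z_{q+1}-z_q\|_{C^1}\leq C\delta^{1/2}\,,\\
|D^2z_{q+1}|\leq C\mu^{N+1}\lambda\,,
\end{gathered}
\end{equation}
with $C$ independent of $\mu$. This proves \eqref{ind} for $q+1$, once $\mu$ and
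then $p_0$ are large.

By interpolation and the choice of $N$, there is $\sigma>0$ such that
$\|z_{q+1}-z_q\|_{C^{1,\alpha}}\leq C(\mu)\mu^{-\sigma q}$. The limit $U_p(s)$ of
$u_0+z_q$ is thus holomorphic in $s$ with values in $C^{1,\alpha}$, and for real
$s$ it is an isometric immersion. Cauchy's estimate gives
\[
\|U_p(s)-u_0\|_{C^{1,\alpha}}+\|\partial_sU_p(s)\|_{C^{1,\alpha}}
\leq C(\mu)\mu^{-\sigma p}\qquad(0\leq s\leq1)\,.
\]
For $s=0$ the first step does nothing, so $U_p(0)=U_{p+1}(1)$. We let $u_t$ run
through $U_p(s)$, $0\leq s\leq1$, with $s$ affine in
$t\in[p_0/(p+1),p_0/p]$. This is a Lipschitz path in $C^{1,\alpha}$ that starts
at $u_0$.

It remains to see that $u_t$ is not smooth for $t>0$. Let
$v_t=u_t\cdot\nu(0)$. For $u_t=U_p(s)$ and large $p_0$, \eqref{incr} gives
\[
v_t(0)-v_0(0)\geq\delta_{p+1}-C\delta_p/\lambda_p>0\,.
\]
If $u_t$ were smooth, both $v_t$ and $v_0$ would satisfy \eqref{darboux} in
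$B_{2r}$, with positive definite Hessians. Their difference would solve a linear
elliptic equation without a zeroth order term, and it vanishes outside $B_r$.
This contradicts the maximum principle.
\end{proof}

\end{document}
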